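# A $(\log k)^{1/2+o(1)}$-Approximation for All-or-Nothing Multicommodity Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the All-or-Nothing Flow problem (ANF), we are given an undirected graph with integral edge capacities and $k$ pairs of vertices. We must choose as many pairs as possible so that one flow unit can be sent between every chosen pair simultaneously. Chekuri, Khanna and Shepherd gave an $O(\log^2k)$-approximation in 2005, and Andrews et al. proved that the problem is hard to approximate within $(\log n)^{1/2-\epsilon}$ on $n$-vertex graphs. Bansal, Jambulapati and Saranurak recently asked whether the upper bound can be lowered to $\log^{1+o(1)}k$.

We give a randomized $O(\sqrt{\log k}\,(\log\log k)^2)$-approximation algorithm that respects all capacities exactly. The exponent $1/2$ matches the hardness result. Our main tool is a sampling theorem for multicommodity demands whose endpoints are spread over many vertices. Its loss is the stretch of a spanner, which can be much smaller than the flow-cut gap.

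## 1 Introduction

An instance of All-or-Nothing Flow (ANF) consists of an undirected $n$-vertex graph $G$ with positive integral edge capacities, and demand pairs $(s_1,t_1),\dots,(s_k,t_k)$. A set of pairs is *routable* if some multicommodity flow obeys the capacities and sends one unit between the vertices of each pair in the set. The goal is to find a routable set of maximum cardinality. The unit of a pair may be split among many paths, but a pair that receives less than a full unit does not count. Thus ANF lies between Edge-Disjoint Paths and maximum multicommodity flow. In the standard LP relaxation, each pair may send any amount between $0$ and $1$, and the total amount is maximized.

The problem was introduced by Chekuri, Khanna and Shepherd [CKS13], who obtained a polylogarithmic approximation using Räcke's oblivious routing [Räc02]. They then developed well-linked decompositions and improved the ratio to $O(\log^2k)$ [CKS05]. These decompositions became the basis of the algorithms for Edge-Disjoint Paths with constant congestion [Chu12, CL12]. Constant-factor approximations for ANF are known in trees [GVY97] and in planar graphs [KK13].

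On the negative side, Andrews, Chuzhoy, Guruswami, Khanna, Talwar and Zhang [ACG+10] showed that, for every fixed $\epsilon>0$, ANF has no $(\log n)^{1/2-\epsilon}$-approximation unless $\mathsf{NP}\subseteq\mathsf{ZPTIME}(n^{\operatorname{polylog}n})$. The $O(\log^2 k)$ upper bound for general graphs has stood for two decades. Recently, Bansal, Jambulapati and Saranurak [BJS26] obtained expander decompositions with almost optimal overhead, and asked whether ANF has a $\log^{1+o(1)}k$-approximation. We answer this question with a ratio that is almost quadratically better.

**Theorem 1.1.** There is a randomized polynomial-time algorithm that, given an instance of ANF with $k$ pairs whose LP relaxation has value $K$, with high probability computes a routable set of
$$\Omega\left(\frac{K}{\sqrt{\log k}\,(\log\log k)^2}\right)$$
pairs, together with a flow that routes them.

Combined with [ACG+10], this determines the approximability of the problem up to lower-order factors.

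**Corollary 1.2.** On instances with $k\le\operatorname{poly}(n)$, ANF has a randomized $(\log n)^{1/2+o(1)}$-approximation, and the integrality gap of its LP relaxation is at most $(\log n)^{1/2+o(1)}$. The exponent matches the $(\log n)^{1/2-\epsilon}$ hardness of approximation.

### 1.1 Our Techniques

The algorithm of [CKS05] cuts the graph into pieces in which the terminals can route a product demand. It loses one logarithmic factor in the recursion and another in the flow-cut gap. We instead sample the paths of an LP solution at rate $1/\alpha$, where $\alpha$ is slightly larger than $\gamma\approx\sqrt{\log k}$, and show that most sampled pairs can be routed in full.

**Sampling flat demands.** Suppose that every terminal has been replaced with a distribution that is spread over terminals of total LP weight at least $M$. By duality, routing the sampled demands amounts to bounding their total length in every metric. There are too many metrics for a direct union bound, so we compress them in two steps. Correlated sampling [KT02, Hol07] replaces each distribution with a representative from a common list of about $K/M$ points. A spanner [ADD+93] then describes the metric on that list, up to stretch $O(\tau)$, using about $(K/M)^{1+1/\tau}$ edges. When $M=2^\gamma$ and $\tau=2\gamma$, this description is much shorter than the sample. A union bound in the spirit of cut sparsification [BK96] now applies, and it loses only a factor $O(\gamma)$.

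**Spreading or cutting.** We try to spread the terminals to weight $2^\gamma$ with constant congestion. If this fails, the dual solution is a spreading metric in the sense of [ENRS99]. The random partition of [CKR04, FRT04] turns it into a set of $O(\gamma K)$ edges whose removal leaves pieces of weight $2^{O(\gamma)}$. A typical LP path uses $O(\gamma)$ of these edges, so a sampled path can usually have them to itself. Inside such a piece, stretch $O(\gamma)$ already gives spanners of linear size. It is then enough to spread the terminals to weight $\operatorname{poly}(\gamma)$. We arrange this by a variant of the bounded-size well-linked decomposition of [Chu12], losing a factor $O(\log^2\gamma)$.

**Achieving congestion 1.** A sampled terminal must send out a whole unit while leaving room on every edge for the spread-out flows of the other pairs. As in [CKS13, CKS05], we group terminals along a spanning tree and use 2-edge-connectivity to split the unit. A path may visit about $\gamma$ pieces and must succeed in all of them. We therefore give a construction that serves every terminal and fails only when two sampled paths collide.

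### 1.2 Organization

Section 2 contains preliminaries. In Section 3 we state a decomposition theorem and a routing theorem, and derive Theorem 1.1 from them. Section 4 proves the sampling theorem. Sections 5 and 6 prove the decomposition theorem and the routing theorem, respectively.

## 2 Preliminaries

Logarithms are to base 2. We replace an edge of capacity $c$ by $\min\{c,k\}$ parallel edges, so all graphs are undirected multigraphs with unit capacities. For a vertex set $A$, we write $\delta(A)$ for the set of edges with exactly one endpoint in $A$.

**Flows and Demands.** A *flow* $f$ is a finite collection of walks with non-negative weights. Its *load* $f(e)$ is the total weight passing through edge $e$, and its *congestion* is the maximum load. A *demand* is a function $D:V\times V\to\mathbb R_{\ge0}$. A flow *routes* $D$ if its walks from $u$ to $v$ have total weight $D(u,v)$, for all $u,v$.

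For distributions $\mu,\nu$ on $V$, the demand $\mu\times\nu$ is given by $(u,v)\mapsto\mu(u)\nu(v)$. If the first vertices of a unit flow $f$ are distributed as $\mu$ and its last vertices as $\nu$, then $f(\delta(A))\ge|\mu(A)-\nu(A)|$ for every $A$.

**Lengths and Duality.** For edge lengths $\ell\ge0$, we write $\|\ell\|=\sum_e\ell(e)$. We denote shortest-path distances by $\operatorname{dist}_\ell$, and closed balls by $B(v,r)$. The *deficit* $\operatorname{def}_c(D)$ is the least total amount that must be removed from $D$ so that the rest can be routed with congestion $c$. An optimal flow can be found in polynomial time, and LP duality gives
$$\operatorname{def}_c(D)=\max_{\ell\ge0}\Big\{\sum_{u,v}D(u,v)\min\{1,\operatorname{dist}_\ell(u,v)\}-c\|\ell\|\Big\}.\tag{1}$$

**Spanners.** Metrics may assign distance $0$ to distinct points.

**Theorem 2.1 ([ADD+93]).** For every metric $d$ on $m$ points and every integer $\tau\ge1$, there is a graph on these points with $O(m^{1+1/\tau})$ edges, weighted by $d$, whose shortest-path metric lies between $d$ and $3\tau d$.

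**Grouping Along a Tree.** The following standard observation is proved in Appendix A.

**Observation 2.2.** Let $Q\ge1$. Suppose that items of weight at most $1$ each, and of total weight at least $Q$, are placed at the nodes of a tree.

1. If the tree has maximum degree at most $3$ and each node holds at most one item, then its nodes can be efficiently partitioned into subtrees, each of weight in $[Q,4Q]$.
2. In general, the items can be efficiently partitioned into groups, each of weight in $[Q,4Q]$, that are spanned by edge-disjoint subtrees.

## 3 High-Level Overview of the Algorithm

We use the parameters
$$\gamma=\lceil\sqrt{\log k}\,\rceil,\quad \tau=2\gamma,\quad \varepsilon=10^{-4},\quad \beta=C_1\lceil\log\gamma\rceil^2,\quad Q=6\beta/\varepsilon,\quad \alpha=C_2\gamma Q.$$
Here $C_1$ is a large constant, and $C_2$ is a large constant chosen after it. Constants hidden in the intermediate $O(\cdot)$ bounds do not depend on $C_2$. We assume that $k$ exceeds a sufficiently large constant, since otherwise routing a single pair suffices. Note that $\alpha=O(\sqrt{\log k}\,(\log\log k)^2)$.

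### 3.1 Path Systems and Good Pieces

A *path system* is a family of simple paths $P$ with weights $0<x_P\le1$ that form a flow of congestion at most $1$. Its *value* is $\sum_Px_P$.

Let $X$ be a set of edges. The components of $G\setminus X$ are called *pieces*. Deleting $X$ breaks every path $P$ into *segments*, some of which may be single vertices. Each segment has two *tokens* of weight $x_P$, one at each end. We write $w_a$ for the weight of token $a$, and $w(A)$ for the total weight of the tokens located in a vertex set or subgraph $A$. Adding an edge to $X$ adds token weight at most $1$ at each of its endpoints.

**Definition 3.1 (Spreading).** Let $\omega$ be a measure on the vertices of a graph $H$, and let $0<M\le\omega(H)$. A distribution $\pi$ is *$(\omega,M)$-flat* if $\pi(u)\le\omega(u)/M$ for all $u$. A measure $z$ *spreads over $(\omega,M)$ with congestion $c$* if there are unit flows $f_v$ in $H$, each from a vertex $v$ to an $(\omega,M)$-flat distribution, such that $\sum_vz(v)f_v$ has congestion at most $c$.

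Any mixture of flat distributions is flat.

**Definition 3.2 (Good Piece).** A piece $H$ is *tiny* if $w(H)\le8Q$. Tiny pieces are *good*. Any other piece is *good* if each of its bridges has a side of token weight at most $Q$, and it has one of the following two types.

- *Small:* $w$ spreads in $H$ over $(w,\frac34w(H))$ with congestion $\beta$.
- *Large:* $w$ spreads in $H$ over a given pair $(\omega,M)$ with congestion $\beta$, where $\omega$ is supported on at most $k^2$ vertices and $1\le M\le\omega(H)\le k^2$.

The *cost* of a large piece is $\operatorname{cost}(H)=\lceil\omega(H)/M\rceil^{1+1/\tau}$. Tiny and small pieces have cost $0$.

### 3.2 The Decomposition Theorem and the Routing Theorem

**Theorem 3.3.** There is a randomized algorithm with expected polynomial running time whose input is a path system of value $K\le k$, with all path endpoints in a set of at most $2k$ vertices. It decreases or deletes weights to obtain a path system of value at least $K/16$, and it computes a set $X$ of $O(\gamma K)$ edges. For the new system and $X$, all pieces are good, and their total cost is $O(K/\gamma^5)$.

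**Theorem 3.4.** Let $H$ be a good piece, and let $\Gamma=O(\gamma)$. Let $S$ contain each path $P$ independently with probability $p_P\le x_P/\alpha$, where $p_P=0$ if $P$ has more than $\Gamma$ segments. There is a polynomial-time algorithm that, given $S$, declares some paths of $S$ *failed*, and assigns a function $c_P:E(H)\to\mathbb R_{\ge0}$ to every other path of $S$, such that:

1. $\sum_Pc_P(e)\le1$ for every $e\in E(H)$;
2. every cut of $H$ that separates the ends of a segment of $P$ has $c_P$-capacity at least $1$; and
3. the expected number of failed paths is $O\big(Q\,w(H)/\alpha^2+\gamma^3\operatorname{cost}(H)\big)$.

### 3.3 Completing the Proof of Theorem 1.1

We solve the LP relaxation and decompose its solution into a path system of polynomial size and value $K$. The paths of each demand pair have total weight at most $1$. We apply Theorem 3.3 to this system. The resulting total token weight is at most $2K+2|X|=O(\gamma K)$.

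We have $\sum_Px_P|E(P)\cap X|\le|X|$. By Markov's inequality, for some $\Gamma=O(\gamma)$, the paths with at most $\Gamma$ segments have total weight at least $K/32$. We place each such path in $S$ independently with probability $x_P/\alpha$. Thus $\mathbf E|S|\ge K/(32\alpha)$.

Next we apply Theorem 3.4 to every piece. We discard a path of $S$ if it fails in some piece, or if it shares its demand pair or an edge of $X$ with another path of $S$. The expected number of discarded paths is at most
$$O\Big(\frac{Q\gamma K}{\alpha^2}\Big)+O\Big(\frac K{\gamma^2}\Big)+\frac{K+|X|}{\alpha^2}\le\frac K{64\alpha},$$
since $C_2$ is large and $\alpha=o(\gamma^2)$.

For each remaining path $P$, combine its functions $c_P$ from all pieces. On $X$, set $c_P=1$ on the edges of $P$ and $c_P=0$ elsewhere. These functions sum to at most $1$ on every edge of $G$. A cut separating the ends of $P$ must separate the ends of one of its segments, or of one of its edges in $X$. Its $c_P$-capacity is therefore at least $1$. By the max-flow min-cut theorem, the pair of $P$ can send one unit within the capacities $c_P$.

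We obtain a routable set of expected size at least $K/(64\alpha)$. Its size is at most $k$, and $K\ge1$ unless no pair is connected. So the best of polynomially many repetitions has size $\Omega(K/\alpha)$ with high probability. ∎

## 4 Sampling Flat Demands

In this section we prove our main technical tool.

**Theorem 4.1.** Let $H$ be a connected graph, let $\omega$ be a measure on its vertices, let $0<M\le\omega(H)$, and let $m=\lceil\omega(H)/M\rceil$. For every $P$ in a finite index set, let $D_P$ be a sum of at most $\Gamma$ demands $\mu\times\nu$, with $\mu$ and $\nu$ both $(\omega,M)$-flat. Let $\xi_P\in\{0,1\}$ be independent random variables with means $p_P$.

Suppose that $N$ is an integer that upper-bounds the support size of $\omega$, the number of distinct distributions used, $2m$, and $6\tau\Gamma\sum_Pp_P$. If $\sum_Pp_PD_P$ can be routed with congestion $c$, then
$$\mathbf E\Big[\operatorname{def}_{6\tau c}\Big(\sum_P\xi_PD_P\Big)\Big]=O\big(\Gamma\,m^{1+1/\tau}\log N\big).$$

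**Proof.** For a metric $d$ on $V(H)$, write $d(P)=\sum_{u,v}D_P(u,v)d(u,v)$. If $d=\min\{1,\operatorname{dist}_\ell\}$, the assumed routing gives $\sum_Pp_Pd(P)\le c\|\ell\|$. By (1), the deficit is therefore at most
$$Z=\sup_d\ \sum_P(\xi_P-6\tau p_P)\,d(P),$$
where $d$ ranges over all metrics with values in $[0,1]$.

*Step 1: Choosing representatives.* A *list* consists of $m$ independent entries $(u_j,\theta_j)$. The vertex $u_j$ is drawn from $\omega/\omega(H)$, and $\theta_j$ is independent of it and uniform in $[0,1]$. A flat distribution $\mu$ *accepts* entry $j$ if $\theta_j\le M\mu(u_j)/\omega(u_j)$. Its *representative* is the first entry it accepts.

By flatness, the threshold is at most $1$. So the probability that entry $j$ is accepted and $u_j=u$ equals $M\mu(u)/\omega(H)$. Hence the representative exists with probability
$$q=1-(1-M/\omega(H))^m\ge1-1/e,$$
which does not depend on $\mu$. Given that it exists, its vertex has distribution $\mu$.

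Draw two independent lists. For each term $\mu\times\nu$ of $D_P$, take the representative of $\mu$ in the first list and that of $\nu$ in the second. Let $y(P)$ be the sum of the $d$-distances between the two representatives, over the terms for which both exist. For every fixed $d$,
$$\mathbf E_{\rm lists}[y(P)]=q^2d(P).\tag{2}$$

*Step 2: Compressing the metric.* Consider the metric $\lceil Nd\rceil/N$ on the $2m$ entries. Take a spanner for it from Theorem 2.1, and let $\tilde d$ be the spanner's metric truncated at $1$. Then $d\le\tilde d\le3\tau(d+1/N)$. Define $\tilde y(P)$ in the same way as $y(P)$, with $\tilde d$ in place of $d$. We get
$$y(P)\le\tilde y(P)\le3\tau y(P)+3\tau\Gamma/N,\qquad 0\le\tilde y(P)\le\Gamma.\tag{3}$$

Let $\mathcal F$ be the set of all vectors $\tilde y$ that arise from any metric and any two lists. This set does not depend on $\xi$, and it contains the zero vector. A vector $\tilde y$ is determined by two things:

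- For each of the $2m$ entries, the set of distributions that accept it. There are at most $N(N+1)$ possibilities per entry, since there are at most $N$ choices of $u_j$, and the thresholds at $u_j$ divide $[0,1]$ into at most $N+1$ intervals.
- The weighted spanner on the entries. It has $O(m^{1+1/\tau})$ edges, with at most $N^2(N+1)$ possibilities for each.

Therefore $\ln|\mathcal F|=O(m^{1+1/\tau}\log N)$.

*Step 3: The union bound.* Let $Y=\max_{\tilde y\in\mathcal F}\sum_P(\xi_P-2p_P)\tilde y(P)$, so $Y\ge0$. By (3), for every $\xi$, every $d$, and all lists,
$$\sum_P(\xi_P-6\tau p_P)y(P)\le\sum_P(\xi_P-2p_P)\tilde y(P)+\frac{6\tau\Gamma}N\sum_Pp_P\le Y+1.$$
Fix $\xi$ and $d$, and average over the lists. By (2), and since $q^2\ge1/3$, we obtain $Z\le3(Y+1)$.

For $s\in[0,1]$, we have $\mathbf E[e^{s\xi_P}]\le\exp(p_P(e^s-1))\le e^{2p_Ps}$. Applying this with $s=\tilde y(P)/\Gamma$ and using independence gives $\mathbf E[e^{Y/\Gamma}]\le|\mathcal F|$. By Jensen's inequality, $\mathbf E[Y]\le\Gamma\ln|\mathcal F|$, and the theorem follows. ∎

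## 5 From a Path System to Good Pieces: Proof of Theorem 3.3

### 5.1 Spreading or Cutting

Throughout this subsection, $H$ is a connected graph, $\omega$ is a measure on its vertices, and $2\le M\le\omega(H)$. Given lengths $\ell$, let
$$R(v)=\min\{R\ge0:\omega(B(v,R))\ge M\}.$$
Note that $|R(u)-R(v)|\le\operatorname{dist}_\ell(u,v)$.

**Lemma 5.1.** Given $c>0$, we can compute in polynomial time a measure $z\le\omega$ that spreads over $(\omega,M)$ with congestion $c$, and lengths $\ell$, such that
$$c\|\ell\|+\sum_v\omega(v)\max\{0,1-R(v)\}\le z(H).$$

**Proof.** Maximizing $z(H)$ is a linear program of polynomial size. Each vertex $v$ sends an amount $z(v)\le\omega(v)$, of which at most $z(v)\omega(u)/M$ ends at $u$, and the total congestion is at most $c$. Let $\ell$ be optimal dual multipliers of the congestion constraints. By strong duality, the optimum equals
$$c\|\ell\|+\sum_v\omega(v)\max\{0,1-\rho(v)\},$$
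where $\rho(v)$ is the least expected distance from $v$ to a flat distribution. The normalized restriction of $\omega$ to $B(v,R(v))$ is flat, so $\rho(v)\le R(v)$. ∎

**Lemma 5.2.** Let $r>0$, and let $U$ be a non-empty set of vertices with $R(v)>16r$ for all $v\in U$. Let $L$ be the total length of the edges that have an endpoint within distance $4r$ of $U$. Then $L\ge r$. Moreover, in expected polynomial time, we can compute a set $U'\subseteq U$ with $\omega(U')\ge\omega(U)-L/r$, and disjoint vertex sets $A_1,A_2,\dots$, such that:

1. every vertex within distance $r$ of $U'$ lies in some $A_j$;
2. for each $j$, the vertices within distance $r$ of $A_j$ have $\omega$-weight less than $M$; and
3. $\sum_j|\delta(A_j)|=O(\log M)\cdot L/r$.

**Proof.** Choose a maximal set of *centers* in $U$ with pairwise distances greater than $2r$. Every center has a vertex at distance greater than $16r$ from it. View the edges as intervals, and take the initial portion of length $r$ of a shortest path from the center to that vertex. These portions are disjoint, and they lie on edges counted in $L$. So there are at most $L/r$ centers, and in particular $L\ge r$.

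Assign each vertex of $U$ to a center within distance $2r$. Keep only the centers that receive $\omega$-weight at least $1$, and let $U'$ be the set of vertices assigned to them. Then $\omega(U')\ge\omega(U)-L/r$.

Following [CKR04], order the kept centers randomly as $v_1,v_2,\dots$, and choose $\rho\in[3r,4r]$ uniformly. Let $A_j=B(v_j,\rho)\setminus\bigcup_{i<j}B(v_i,\rho)$. The first property holds because $\rho\ge3r$. The second holds because $\omega(B(v_j,5r))<M$.

For the third property, consider the kept centers within distance $4r$ of a fixed vertex. All vertices assigned to them lie within distance $10r$ of any one of them, so there are fewer than $M$ such centers. Thus fewer than $2M$ centers can reach an endpoint of a given edge $e$. Sort these by their distance to the nearer endpoint.

The edge $e$ is cut only if the first ball that contains an endpoint of $e$ contains exactly one endpoint. The $i$th center in sorted order separates the endpoints with probability at most $\ell(e)/r$. Given this, its ball is the first to reach $e$ with probability at most $1/i$. So $e$ is cut with probability $O(\log M)\ell(e)/r$. Only edges counted in $L$ can be cut, and each lies in at most two sets $\delta(A_j)$. We repeat the experiment until the total is at most twice this bound on its expectation. ∎

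### 5.2 Part 1: The Coarse Partition

We start with $X=\emptyset$, so the token weight is $2K$. While some component has a bridge whose two sides both have original token weight at least $8$, we add the bridge to $X$. This happens at most $K/4$ times. We then delete all paths that use these bridges, losing value at most $K/4$.

All required bounds are additive, so we process each component separately. From now on $G$ denotes one component, and $K$ denotes the value of its paths. Every bridge of $G$ has a side of token weight less than $8$.

Let $M=2^\gamma$. If $K<M$, we go directly to Part 2. Otherwise, orient each path arbitrarily, and let $\omega(v)$ be the total weight of the paths that start at $v$. Apply Lemma 5.1 with $c=2^{10}$.

**Case 1: $z(G)\ge K/2$.** Multiply the weight of every path starting at $v$ by $z(v)/\omega(v)$. The new value is $z(G)\ge K/2$. The token at the start of a path follows the spreading flow of its vertex. The token at the other end first travels back along the path, and then does the same. So the new token measure spreads over $(\omega,M)$ with congestion $2^{11}+1\le\beta$.

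Token weights only decreased, so the bridge condition holds. Therefore $G$ is a large piece. Since $k^{1/\tau}\le2^{\gamma/2}$, its cost is at most $(2K/M)\cdot2^{\gamma/2}=O(K/\gamma^5)$. This component needs no further processing.

**Case 2: $z(G)<K/2$.** Let $r=1/64$ and $U=\{v:R(v)>16r\}$. Lemma 5.1 gives $\|\ell\|/r<K/32$. It also gives $\frac34\omega(V\setminus U)<K/2$, so $\omega(U)>K/3$.

Apply Lemma 5.2, and add all edges of $\bigcup_j\delta(A_j)$ to $X$. There are $O(\gamma K)$ of them. Keep only the paths that start in $U'$ and have length at most $r$. The paths longer than $r$ have total weight at most $\|\ell\|/r$, so the remaining value is at least
$$K/3-K/32-K/32>K/4.$$
By Markov's inequality, we can further restrict to paths with $O(\gamma)$ edges in $X$, and retain value at least $K/8$.

Every remaining path lies in $\bigcup_jA_j$. A path that meets $A_j$ starts within distance $r$ of $A_j$, so these paths have total weight less than $M$. Each of them has $O(\gamma)$ tokens. We proceed to Part 2.

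### 5.3 Part 2: Refining the Pieces

On entering Part 2, every piece has token weight $O(\gamma2^\gamma)$, and the total token weight is $O(\gamma K)$. The path weights no longer change. Let
$$M_0=\gamma^6,\qquad J=\lfloor\log M_0\rfloor,\qquad \varphi=\frac1{18(J+1)}.$$
For a piece $H$, let $M_H=\min\{M_0,\frac34w(H)\}$.

**Claim 5.3.** Suppose that $H$ is not tiny, and that $w$ does not spread in $H$ over $(w,M_H)$ with congestion $\beta$. Then we can find, in expected polynomial time, a set $A\subseteq V(H)$ with $0<w(A)<M_H$ and $|\delta_H(A)|\le\varphi\,w(A)$.

**Proof.** Apply Lemma 5.1 with $\omega=w$, $M=M_H$ and $c=\beta$. Since $z(H)<w(H)$, we get $\beta\|\ell\|<\sum_vw(v)R(v)$.

For every $r=2^j$ with $j\in\mathbb Z$, let $U_r=\{v:16r<R(v)\le32r\}$, and let $L_r$ be the corresponding quantity $L$ of Lemma 5.2. A vertex $u$ within distance $4r$ of $U_r$ has $12r<R(u)\le36r$, which holds for at most two values of $r$. Hence $\sum_rL_r\le4\|\ell\|$. Since $\sum_r32r\,w(U_r)>\beta\|\ell\|$, some $r$ satisfies $w(U_r)>\beta L_r/(128r)$.

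Apply Lemma 5.2 to this set $U_r$. The resulting sets each have weight less than $M_H$, and their total weight is at least $\beta L_r/(256r)>0$. Their total boundary is $O(\log\gamma)L_r/r$. If $C_1$ is large enough, one of them has the required properties. ∎

We apply the following two rules to non-tiny pieces $H$ for as long as possible, updating the segments and tokens after each application.

- If $H$ has a bridge whose sides both have weight greater than $Q$, let $A$ be one side, and add the bridge to $X$.
- If Claim 5.3 applies to $H$, add $\delta_H(A)$ to $X$.

**Claim 5.4.** The number of edges added inside an initial piece of weight $W$ is at most $W$.

**Proof.** Let $\psi(y)=\sum_{j=0}^J\max\{0,y-2^j\}$. This function is non-negative, superadditive, and $(J+1)$-Lipschitz. We use the potential $\sum_H\psi(w(H))$, summed over the current pieces inside the initial one. It starts at no more than $(J+1)W$.

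Consider a step that adds $h\ge1$ edges. Let $a=w(A)$ and $b=w(H)-a$ before the step, and let $s=\min\{a,b,M_0\}$. Under the first rule, $h=1\le\varphi s$, since $Q,M_0\ge1/\varphi$. Under the second, $a<M_0$ and $a\le3b$, so $h\le\varphi a\le3\varphi s$. In both cases $s\ge6(J+1)h$.

Choose $j\in\{0,\dots,J\}$ with $s/2<2^j\le s$. The $j$th term of $\psi$ shows that $\psi(a+b)-\psi(a)-\psi(b)\ge2^j>s/2$. The new tokens add weight at most $h$ to each side. Splitting a side into its components cannot increase the potential. So the potential drops by at least $s/2-2(J+1)h\ge(J+1)h$, and the claim follows. ∎

Thus Part 2 terminates, adds $O(\gamma K)$ edges, and at most triples the token weight inside each initial piece. At termination, every non-tiny piece $H$ satisfies the bridge condition, and $w$ spreads in it over $(w,M_H)$ with congestion $\beta$.

If $M_H=\frac34w(H)$, the piece is small. Otherwise it is large, with $\omega=w$ and $M=M_0$. The size conditions hold because the total token weight is $O(\gamma k)$, and tokens lie only at terminals and at endpoints of edges of $X$. Since $w(H)=O(\gamma2^\gamma)$ and $\tau=2\gamma$, the cost of such a piece is $O(w(H)/M_0)$. The total cost is $O(\gamma K/M_0)=O(K/\gamma^5)$. This completes the proof of Theorem 3.3. ∎

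## 6 Routing Inside a Good Piece: Proof of Theorem 3.4

Suppose first that $H$ is tiny. If exactly one sampled path has segments in $H$, we give it $c_P\equiv1$. If several do, they all fail. The expected number of failures is at most $(w(H)/\alpha)^2\le8Q\,w(H)/\alpha^2$. From now on, $w(H)>8Q$.

### 6.1 The Core and its Clusters

Each bridge of $H$ has exactly one side of weight at most $Q$. Direct the bridge away from that side. In the tree of 2-edge-connected components, no node has two outgoing edges, since the heavy side of one would lie in the light side of the other. So the tree has a unique sink, which we call the *core*.

A *pendant part* consists of a bridge incident to the core, together with its light side. We contract every pendant part into its core vertex, and project all tokens, segments, flows and measures accordingly. Projection preserves flatness and does not increase any load. Thus each token $b$ has a unit flow $f_b$ in the core, from its vertex to a flat distribution, and $\sum_bw_bf_b$ has congestion at most $\beta$.

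Build an auxiliary graph $H'$ by replacing each core vertex with a cycle of length at least $3$. The cycle has a separate node for each incident edge and for each token at that vertex. The graph $H'$ is 2-edge-connected and has maximum degree at most $3$. We identify tokens with their nodes. Flows and distributions in $H'$ are viewed as flows and distributions in the core, by contracting the cycles.

Apply Observation 2.2(1) to a spanning tree of $H'$. It partitions the nodes into at least two *clusters* $C$, each spanned by a tree $T_C$ and having weight in $[Q,4Q]$. The *center* of $C$ is a node whose removal from $T_C$ leaves components of weight at most $w(C)/2$.

**Claim 6.1.** For every token $a$ in a cluster $C$, there are two edge-disjoint paths $P'_a,P''_a$ in $H'$ that start at $a$. The path $P'_a$ lies in $C$ and ends at its center. The path $P''_a$ ends at a node $u_a\notin C$, and all its other nodes lie in $C$.

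**Proof.** Take $H'[C]$, add a node $o$, and direct every edge of $\delta(C)$ into $o$. Add a sink, with one unit-capacity arc from $o$ and one from the center. Consider a cut whose source side $Z$ contains $a$.

If $o\notin Z$, the cut contains all of $\delta_{H'}(Z\cap C)$, which has at least two edges. If $o\in Z$, the cut contains the arc from $o$. It also contains either the arc from the center or an edge of $T_C$. So there is an integral flow of value $2$ from $a$ to the sink, and it yields the two paths. ∎

### 6.2 Heavy Flows and Light Flows

Many paths $P''_a$ may end in the same cluster, so we group their endpoints again. Let $\kappa=16/\varepsilon$. Each token $b$ defines two *items*: a *resident* item of weight $w_b$ at node $b$, and a *visiting* item of weight $w_b/\kappa$ at node $u_b$. In each tree $T_C$, apply Observation 2.2(2) to the items located there. This gives *groups* of weight in $[Q,4Q]$, spanned by edge-disjoint subtrees.

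A *bin* is either a group, or the set of all resident items of a cluster. Token $a$ *uses* two bins: the resident items of its own cluster, and the group containing its visiting item. The tokens that use any one bin have total weight at most $4\kappa Q$.

For a bin $B$, divide one unit among its items in proportion to their weights, and let $\lambda_B$ be the resulting distribution on nodes. The *light flow* $g_B$ starts from $\lambda_B$. It returns the share of the visiting item of each token $b$ from $u_b$ to $b$ along $P''_b$. It then sends every share that belongs to token $b$ along $f_b$. Each share ends in a flat distribution.

For a token $a$, let $\lambda_a$ and $g_a$ be the averages of $\lambda_B$ and $g_B$ over the two bins that $a$ uses. Let $\mu_a$ be the flat distribution at which $g_a$ ends.

The *heavy flow* $h_a$ goes from $a$ to $\lambda_a$. It sends half a unit along $P'_a$, and distributes it from the center along $T_C$. It sends the other half along $P''_a$, and distributes it from $u_a$ along the subtree of the group.

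**Claim 6.2.**

1. Every flow $h_a$ has congestion at most $3/4$.
2. The flow $\sum_Bg_B$, summed over all bins, has congestion at most $\varepsilon$.
3. The flow $\sum_aw_a(h_a+g_a)$ has congestion $O(Q)$.

**Proof.** The paths $P'_a$ and $P''_a$ are edge-disjoint and carry $1/2$ each. Distributing from the center adds at most $1/4$ to any edge. The subtree of the group lies in a different cluster and carries at most $1/2$. This proves the first assertion.

The two items of token $b$ occur in three bins in total, with share at most $w_b/Q$ in each. So the flows $f_b$ contribute congestion at most $3\beta/Q=\varepsilon/2$. The path $P''_b$ carries at most $w_b/(\kappa Q)$. An edge lies on such paths only for tokens of at most two clusters, so these paths contribute at most $8/\kappa=\varepsilon/2$. This proves the second assertion.

An edge carries $h_a$ only if $a$ lies in one of at most two clusters or uses one particular group. These tokens have total weight $O(Q)$. Finally, $\sum_aw_ag_a\le2\kappa Q\sum_Bg_B$. This proves the third assertion. ∎

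### 6.3 The Failed Paths

**Conflicts.** Two tokens $a,b$ *conflict* if one of the following holds:

- they come from the same pendant part;
- they use a common bin; or
- $u_a$ lies in the cluster of $b$, or $u_b$ lies in the cluster of $a$.

Tokens that do not conflict have edge-disjoint heavy flows. Indeed, $h_a$ uses only edges inside the cluster of $a$, one edge from that cluster to $u_a$, and the subtree of the group that $a$ uses.

For a fixed token $a$, the tokens in its pendant part, the tokens sharing a bin with it, and the tokens in the cluster of $u_a$ have total weight $O(Q)$. By symmetry, the sum of $w_aw_b$ over all conflicting pairs is $O(Q\,w(H))$. A sampled path fails if one of its tokens conflicts with a token of a different sampled path. The expected number of such failures is $O(Q\,w(H)/\alpha^2)$.

**Connecting the two ends.** This step is performed only if $H$ is large. A segment with tokens $a,b$ is given the demand $\mu_a\times\mu_b$. Let $D_P$ be the sum of these demands over the segments of $P$ in $H$.

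The demand of a segment can be routed by following $g_a$ and $h_a$ backwards, then the segment, and then $h_b$ and $g_b$. By Claim 6.2(3), the demand $\sum_Pp_PD_P$ can therefore be routed in the core with congestion $c=O(Q/\alpha)$. If $C_2$ is large enough, then $6\tau c\le\varepsilon$.

Each $\mu_a$ is determined by two bins. For the path systems produced by Theorem 3.3, which are the only ones we use, $w(H)=O(\gamma k)$, so there are $O(\gamma k)$ bins. Hence Theorem 4.1 applies with $N=k^3$ to the paths with $p_P>0$. We route as much of $\sum_{P\in S}D_P$ as possible in the core with congestion $\varepsilon$. The expected unrouted amount is
$$O(\Gamma\operatorname{cost}(H)\log k)=O(\gamma^3\operatorname{cost}(H)).$$

We divide the flow between each pair of vertices among the segments, in proportion to their demands for that pair. A sampled path fails if more than $1/200$ of the demand of one of its segments is unrouted. This causes $O(\gamma^3\operatorname{cost}(H))$ further failures in expectation, which proves the third property of the theorem.

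Let $m_P$ be the total flow assigned to the segments of $P$. If $H$ is small, let $m_P=0$.

### 6.4 Assigning the Capacities

Let $P$ be a sampled path that did not fail. If it has no segment in $H$, let $c_P=0$. Otherwise, let $g_P$ be the sum of $g_B$ over the distinct bins used by its tokens. Set $c_P=1$ on every pendant part that contains a token of $P$, and $c_P=0$ on the other pendant parts. For a core edge $e$, set
$$c_P(e)=\frac{10}9\max_{a\text{ token of }P}h_a(e)+400\big(g_P(e)+m_P(e)\big).$$

Distinct surviving paths use different pendant parts, different bins, and edge-disjoint heavy flows. So pendant edges receive total capacity at most $1$. By Claim 6.2, a core edge receives at most $\frac{10}9\cdot\frac34+800\varepsilon<1$. This proves the first property.

For the second property, consider a segment of $P$ with tokens $a,b$, and a cut of $H$ that separates its ends. If the cut separates one of the two tokens from the core vertex to which it was moved, then it contains a pendant edge of capacity $1$. Otherwise it induces a cut $(A,\bar A)$ of the core with $a\in A$ and $b\in\bar A$.

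If $\lambda_a(A)\le1/10$, then $h_a(\delta(A))\ge9/10$, and we are done. The same holds if $\lambda_b(\bar A)\le1/10$. We are also done if $g_P(\delta(A))\ge1/400$. Since $g_a,g_b\le g_P$, it remains to consider the case where
$$\lambda_a(A),\ \lambda_b(\bar A)>\frac1{10},\qquad g_a(\delta(A)),\ g_b(\delta(A))<\frac1{400}.\tag{4}$$

**Case 1: $H$ is small.** By symmetry, assume that $w(A)\le w(H)/2$. Every $(w,\frac34w(H))$-flat distribution then has mass at least $1/3$ outside $A$. So at least a third of every share of $g_a$ that starts in $A$ crosses the cut. This gives $g_a(\delta(A))>1/30$, and (4) cannot hold.

**Case 2: $H$ is large.** By (4), both $\mu_a(A)$ and $\mu_b(\bar A)$ exceed $\frac1{10}-\frac1{400}$. So more than $0.009$ of the demand $\mu_a\times\mu_b$ crosses the cut. At most $0.005$ of it is unrouted. Therefore $m_P(\delta(A))>0.004>1/400$, and $c_P(\delta(A))\ge1$.

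This completes the proof of Theorem 3.4, and with it the proof of Theorem 1.1. ∎

## Appendix A: Proof of Observation 2.2

For the first assertion, root the tree at a leaf, so that every node has at most two children. While the remaining tree has weight at least $Q$, detach the subtree of a lowest node whose subtree has weight at least $Q$. Its weight is less than $2Q+1\le3Q$. If any nodes remain at the end, they form a subtree of weight less than $Q$ that is adjacent to the last detached subtree. We merge these two subtrees.

For the second assertion, replace every node with a path that has a separate node for each of its items and each of its incident edges. Apply the first assertion to the resulting tree, and contract the paths. Each original edge lies in at most one of the resulting subtrees. ∎
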